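# Singular chains determine the homotopy type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rivera and Zeinalian recovered the fundamental group of a connected space from its $E_\infty$-coalgebra of chains, taken up to $\Omega$-quasi-isomorphism. They asked whether the integral chains determine the whole homotopy type. We reconstruct the homotopy type functorially, for all connected spaces, in the category of torsion-free coalgebras satisfying a local finiteness condition. Along the way we remove the finite type hypothesis from Mandell's integral theorem, using chains in place of cochains. We also show that the answer is negative if coalgebras with torsion are allowed.

## 1. Introduction

We work over $\mathbb Z$. Let $\chi$ be the surjection operad [BF]. A basis element of $\chi(m)$ is a word $u$ in the letters $1,\dots,m$, and we write $\Delta_u$ for the corresponding cooperation.

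A $\chi$-coalgebra $C$ is *connected* if its underlying dg coalgebra is connected and $C_0=\mathbb Z$ is a sub-$\chi$-coalgebra. Then $\bar C=C/C_0$ is a $\chi$-coalgebra, and $\Omega C=T(s^{-1}\bar C)$ is the cobar construction. A map $f$ is an *$\Omega$-quasi-isomorphism* if $\Omega f$ is a quasi-isomorphism. We call $C$

* *flat* if each $C_n$ is torsion-free;
* *bounded* if for each $c\in\bar C$ there is a $\mu$ such that $\Delta_u(c)=0$ whenever some letter occurs more than $\mu$ times in $u$.

The normalized chains $N(S)$ of a reduced simplicial set are flat and bounded, with $\mu=n+1$ in degree $n$. The same formulas make $N(A)$ a bounded $\chi$-coalgebra for every connected simplicial cocommutative coalgebra $A$. For a pointed connected space put $C(X)=N(\mathrm{Sing}(X,x))$.

Some finiteness is already implicit in [RZ]. The coproduct on $\Omega C$ used there is a sum of infinitely many cooperations, and degrees alone do not make this sum finite when $C_1\neq0$.

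### Previous results

* Rivera and Zeinalian [RZ, Theorems 2.4 and 2.6] recover $\pi_1X$ from $C(X)$ by a functor that inverts $\Omega$-quasi-isomorphisms. Their Question 2.8 asks whether $X\simeq Y$ whenever $C(X)$ and $C(Y)$ are $\Omega$-quasi-isomorphic. They expect this "under mild conditions".
* Rivera, Wierstra and Zeinalian [RWZ1] show that a given map of spaces is a weak equivalence if and only if it induces an $\Omega$-quasi-isomorphism.
* The best integral classification I know for arbitrary $\pi_1$ is in [RWZ2]. It gives $X\simeq Y$ if the *universal covers have finite type* and the zigzag consists of degreewise projective *simplicial cocommutative* coalgebras. That paper conjectures the general statement, both for simplicial coalgebras and for $E_\infty$-coalgebras. For simplicial coalgebras over fields see [RWZ2, RR], and for homology localizations see [St].
* Mandell [M] shows that integral $E_\infty$-cochains determine *nilpotent spaces of finite type*. Bachmann and Burklund [BB] remove finite type from the $p$-adic theory, and Riedel [Ri] lifts their result to Witt vectors. Simply connected spaces are treated integrally, with other notions of coalgebra, in [Sm, BH].

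### New results

Let $\mathcal S$ be the $\infty$-category of spaces.

**Theorem A.** *There is a functor $\rho$ from flat bounded connected $\chi$-coalgebras to $\mathcal S_*$ that inverts $\Omega$-quasi-isomorphisms, together with a natural equivalence*
$$\rho(C(X))\simeq X$$
*for all pointed connected spaces $X$. Consequently:*

1. *$X$ and $Y$ are weakly equivalent if and only if $C(X)$ and $C(Y)$ are joined by a zigzag of $\Omega$-quasi-isomorphisms of flat bounded connected $\chi$-coalgebras.*
2. *After inverting $\Omega$-quasi-isomorphisms, the functor $C$ is split injective on mapping spaces.*
3. *Reduced Kan complexes $S,S'$ are equivalent if and only if $\mathbb Z[S]$ and $\mathbb Z[S']$ are joined by a zigzag of $\Omega$-quasi-isomorphisms of flat connected simplicial cocommutative coalgebras.*

There is no hypothesis on the fundamental group and no finiteness hypothesis on the spaces.

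The main step is independent of point-set models. Let $\mathcal D$ be the bounded-below derived $\infty$-category of $\mathbb Z$, and let $\mathrm{Coalg}$ be the $\infty$-category of $E_\infty$-coalgebras in $\mathcal D$. Write $\mathbb Z[X]\in \mathrm{Coalg}$ for the chains of a space $X$.

**Theorem B.** *There is a functor $R:\mathrm{Coalg}\to\mathcal S$ with a natural map $X\to R(\mathbb Z[X])$ that is an equivalence whenever all components of $X$ are nilpotent.*

The last two theorems concern the hypotheses of Theorem A.

**Theorem C.** *There are a connected simplicial cocommutative coalgebra $A$ and uncountably many pairwise inequivalent simply connected spaces $X$ of finite type, each admitting an $\Omega$-quasi-isomorphism $\mathbb Z[\mathrm{Sing}(X,x)]\to A$.*

Here $N(A)$ is bounded and $H_0\Omega N(A)=\mathbb Z$, so $N(A)$ belongs to the category used in [RZ]. Thus Question 2.8 of [RZ] has a negative answer without flatness, and both conjectures of [RWZ2] fail without flatness.

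Let $F_2\chi\subset\chi$ be the $E_2$-suboperad that produces the coproduct on $\Omega C$ in [RZ].

**Theorem D.** *There is a factorization $F_2\chi\to\mathcal Q\xrightarrow{\sim}\chi$ through an $E_\infty$-operad with the following property. For some inequivalent spaces $X,Y$, the coalgebras $C(X)$ and $C(Y)$ are joined by $\Omega$-quasi-isomorphisms of flat connected $\mathcal Q$-coalgebras.*

So flatness alone does not suffice for a general $E_\infty$-operad. I do not decide whether boundedness can be dropped for the particular operad $\chi$.

## 2. An $E_\infty$-structure on the cobar construction

Let $\mathcal E$ be the Barratt–Eccles operad, with $\mathcal E(0)=\mathbb Z$. A basis of $\mathcal E(r)_d$ consists of the sequences $\theta=(<_0,\dots,<_d)$ of linear orders on $\{1,\dots,r\}$ in which consecutive orders differ. The Alexander–Whitney diagonal $\theta\mapsto\sum\theta'\otimes\theta''$ makes $\mathcal E$ a Hopf operad, so $\mathcal E$-coalgebras form a monoidal category.

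**Proposition 2.1.** *For a bounded connected $\chi$-coalgebra $C$, the dg algebra $\Omega C$ is naturally a monoid in $\mathcal E$-coalgebras. If $e$ is an edge of a reduced simplicial set $S$, then $1+s^{-1}e\in\Omega N(S)$ is group-like.*

Fresse [F] proved the dual statement for bar constructions, where no convergence question arises. For chains of simplicial sets see [Ba, MR]. We need a formula that makes convergence visible, so we give a proof.

### Interval cuts

We recall the conventions of [BF]. A word $u=(u_1,\dots,u_L)\in\chi(m)$ uses every letter and has $u_i\ne u_{i+1}$. On an $n$-simplex, $\Delta_u$ is the sum over cuts $0=n_0\le\dots\le n_L=n$ of terms $\pm F_1\otimes\dots\otimes F_m$. Here $F_b$ is the concatenation of the intervals $[n_{i-1},n_i]$ with $u_i=b$.

Let $\bar\Delta^n$ be $\Delta^n$ with its vertices identified. In $\bar N(\bar\Delta^n)$ a term is nonzero exactly when each $F_b$ has at least two vertices and repeats none. Call such a cut *regular*.

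The sign of a regular cut, which is the product of the position and permutation signs of [BF], can be described as follows. A *slot* is a pair $(b,j)$, where $j$ is a vertex of $F_b$ other than the last. Order the slots lexicographically.

* If the edge $[j,j+1]$ lies in an interval of $b$, label the slot $E_{j+1}$.
* Otherwise $j=n_i$ for a non-final occurrence $u_i$ of $b$. Label the slot $c_i$.

The sign is that of the permutation taking the list (the $c_i$ in order, then $E_1,\dots,E_n$) to the list of labels in slot order.

Table reduction $\mathcal E\to\chi$ [BF] makes $I=N(\Delta^1)$ an $\mathcal E$-coalgebra. The vertices $[0],[1]$ span subcoalgebras, and the edge $\iota$ satisfies
$$\theta(\iota)=\sum \operatorname{sgn}(k_0,\dots,k_d)\;a_1\otimes\dots\otimes a_r. \tag{1}$$
The sum is over sequences of distinct indices with $k_t\le_t k_s$ for all $s,t$, and the sign is that of sorting the sequence. The factor $a_l$ is $\iota$ if $l$ is one of the $k_t$. It is $[0]$ if $l<_tk_t$ for some $t$, and $[1]$ otherwise.

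Indeed, in a nonzero term the edge belongs to a letter $k_d$ that occurs once, after all the non-final occurrences. Those occurrences, $k_0,\dots,k_{d-1}$, end the first $d$ lines of the table. Formula (1) is compatible with deleting an index, so the action includes the counit.

### The universal example

Put $H_n=\Omega N(\bar\Delta^n)$. It is free on generators $g_F$ for $F\subset[n]$ with $|F|\geq2$, where $g_F=s^{-1}F$ if $|F|>2$ and $g_F=1+s^{-1}F$ if $|F|=2$. The differential is
$$Dg_{v_0\dots v_q}=\sum_{i=1}^{q-1}(-1)^{i-1}\bigl(g_{v_0\dots\hat v_i\dots v_q}-g_{v_0\dots v_i}\,g_{v_i\dots v_q}\bigr). \tag{2}$$

Thus $g_F$ is a cube with one coordinate for each inner vertex of $F$. In that coordinate, $[1]$ *skips* the vertex, $[0]$ makes it a *joint* between two factors, and $\iota$ keeps it as an inner vertex, which we call a *star*.

The monomials in the $g_F$ are the cubes of a semi-cubical monoid with chain complex $H_n$. So $H_n$ is a colimit of tensor powers of $I$ along face inclusions, and it is a monoid in $\mathcal E$-coalgebras. We now express this structure through $\chi$.

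Fix $\theta=(<_0,\dots,<_d)$ of arity $r\ge1$, and call $1,\dots,r$ the *rows*. A *state* consists of a time $t\in\{0,\dots,d\}$ and a nonempty set of *open* rows, each carrying a current *bead*. The $<_t$-least open row and its bead are called *active*.

A *history* starts at time $0$ with one open row and ends at time $d$ with one open row. It proceeds by three kinds of move:

* **open:** start a new bead in a row that is $<_t$ the active row;
* **close:** end the active bead, provided another row is open;
* **switch:** replace $t$ by $t+1$, provided this changes the active row.

Number the $m$ beads of a history $h$ by row, and within a row by order of creation. The successive active beads form a word $u(h)\in\chi(m)$ of length $2m-1+d$. Let
$$J_h:\bar C^{\otimes m}\to(\Omega C)^{\otimes r}$$
apply $(s^{-1})^{\otimes m}$ and then multiply the factors in each row.

**Lemma 2.2.** *There are signs $\epsilon(h)$, independent of $n$, such that in $H_n$*
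$$\theta(s^{-1}c)=\sum_h\epsilon(h)\,J_h\Delta_{u(h)}(c). \tag{3}$$

*Proof.* By naturality for face inclusions, take $c=[0,\dots,n]$. A cut for $u(h)$ places the moves of $h$ at vertices, in weakly increasing order. In a regular cut no bead is active twice at one vertex. Hence only opens occur at $0$, and only closes occur at $n$.

For $n=1$ this forces $d=0$. The regular pairs (history, cut) then correspond to the nonempty sets of rows, and so to the terms of $g^{\otimes r}-1^{\otimes r}$.

Let $n\ge2$. By (1), a term on the left of (3) is given by the following choices:

* times $0=t_0\le\dots\le t_{n-1}=d$;
* at each inner vertex $j$, a sequence $(k_t)_{t_{j-1}\le t\le t_j}$ as in (1);
* for each resulting factor $g_F$ with $|F|=2$, one of its summands $s^{-1}F$ and $1$.

Call the resulting factors $s^{-1}F$, of any dimension, the beads.

We build a history with a cut from these data. At $0$, start the beads that begin there, in decreasing $<_0$-order. At an inner vertex $j$, do the following for $t=t_{j-1},\dots,t_j$:

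1. Close the open rows that are $<_tk_t$, in increasing order.
2. In decreasing order, open the beads that begin at $j$ in those rows $l$ for which $t$ is the last time at $j$ with $l<_tk_t$.
3. Switch, if $t<t_j$.

At $n$, close all but the last open bead, in increasing $<_d$-order. The switches are allowed because the row active just before a switch is $>_{t+1}k_{t+1}$. The beads active at $j$ are exactly those containing $j$, and each is active once. So the cut is regular and gives the required faces.

Conversely, take a history with a regular cut, and an inner vertex $j$. At $j$ an open cannot be followed directly by a close. So the moves at $j$ and time $t$ consist of closes followed by opens. Let $k_t$ be the row active between these two groups.

The bead of $k_t$ is active only once at $j$, so it is neither opened nor closed there. It follows that the $k_t$ are distinct and that $k_t\le_tk_s$. A row $l<_tk_t$ is not open at that moment, so it can be given a joint at $j$. A bead opened in that row at time $t$ cannot also be closed at $j$, so $t$ is the last such time. All remaining rows are unchanged and skip $j$. This inverts the construction.

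It remains to compare signs. Take odd symbols $T_1,\dots,T_d$ for the degree of $\theta$, symbols $V_1,\dots,V_{n-1}$ for the cube coordinates, and symbols $s_1,\dots,s_m$ for the suspensions. Label the first slot of bead $b$ by $s_b$. Label the star of $k_t$ at $j$ by $T_{t+1}$ if $t<t_j$, and by $V_j$ if $t=t_j$.

By (1) and the Koszul rule, the coefficient of $J_h(F_1\otimes\dots\otimes F_m)$ on the left of (3) is the sign of the permutation from
$$(s_1,\dots,s_m,T_1,\dots,T_d,V_1,\dots,V_{n-1})$$
to slot order, up to a sign depending only on $m$.

Now identify the two sets of labels. Each non-final occurrence in $u(h)$ is followed by the opening of a bead $b$ or by a switch to a time $t$. Identify its label $c_i$ with $s_b$ or $T_t$ accordingly. Identify $E_{j+1}$ with $V_j$ for $j\geq 1$, and $E_1$ with the suspension symbol of the initial bead. The two reference orders then differ by a permutation depending only on $h$.

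Group the slots into blocks. A block consists of a star, or the first slot of the initial bead, followed by the first slots of the beads $b_1,\dots,b_a$ opened directly after it at that vertex. The cubical labelling of a block has the form $(z,s_{b_1},\dots,s_{b_a})$, and the interval-cut labelling is $(s_{b_1},\dots,s_{b_a},z)$. These cycles have total sign $(-1)^{m-1}$. So the ratio of the two signs depends only on $h$. This comparison also applies when $n=1$. ∎

*Proof of Proposition 2.1.* Fix $\theta$ and $\mu$. We claim that only finitely many histories have every letter occurring at most $\mu$ times. At a fixed time $t$, regard a newly opened bead as a child of the previously active one. This gives a forest with at most $r$ roots, depth less than $r$, and at most $\mu$ children per bead. So $m$ is bounded, and hence so is the length of the history.

Therefore (3) is a finite sum for every bounded $C$. Use it to define $\theta$ on generators, and extend by
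$$\theta(xy)=\sum\pm\theta'(x)\theta''(y),\qquad \theta(1)=\varepsilon(\theta)1^{\otimes r},$$
where $\varepsilon$ is the augmentation of $\mathcal E(r)$. Arity zero acts by the augmentation of $\Omega C$.

We must check compatibility with differentials, permutations, the operadic unit and compositions. Since $\mathcal E$ is a Hopf operad, it suffices to check each identity on a generator $s^{-1}c$. Consider the component of the difference of the two sides with prescribed word lengths, of total length $m$. It is zero for $m=0$. For $m>0$ it is the desuspension of $\Delta_w(c)$, for some $w\in\chi(m)$ independent of $C$ and $c$. By Lemma 2.2, $w$ acts as zero on every $\bar N(\bar\Delta^n)$.

This forces $w=0$. Given a word $u$ of length $L$, cut $[0,2L]$ at the even vertices. The odd vertices of the resulting faces spell out $u$. So this tensor arises from no other word of length $L$ and from no other cut, and it detects the coefficient of $u$ in $w$.

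Naturality is clear from (3). The assertion about edges follows from the case $S=\bar\Delta^1$. ∎

## 3. Comparison with the loop space

**Lemma 3.1.** *There is a functor $\Phi$ from flat non-negatively graded $\mathcal E$-coalgebras to $\mathrm{Coalg}$. It preserves the underlying complex and, up to homotopy, the coproduct and counit.*

*Proof.* Let $P$ be the dg PROP whose symmetric monoidal dg functors to complexes are the $\mathcal E$-coalgebras. The augmentation $P\to P_0=\mathbb Z[\mathrm{Fin}^{op}]$ is a quasi-isomorphism on morphism complexes.

Give cofibrant dg presheaves on $P$ and $P_0$ the Day convolution, and invert quasi-isomorphisms [HA, §4.1.7]. Extension of scalars becomes a symmetric monoidal equivalence $D(P)\simeq D(P_0)$. The presheaf on $P_0$ represented by $1$ is a cocommutative coalgebra. So the corresponding representable object $v\in D(P)$ is an $E_\infty$-coalgebra.

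For a flat $\mathcal E$-coalgebra $H$, the functor $M\mapsto M\otimes_PH^{\otimes\bullet}$ on cofibrant presheaves is symmetric monoidal and has flat values. It preserves quasi-isomorphisms, since these are homotopy equivalences. It therefore induces a symmetric monoidal functor $D(P)\to D(\mathbb Z)$, naturally in $H$. Let $\Phi H$ be the image of $v$. ∎

A monoid $H$ in $\mathcal E$-coalgebras has a simplicial bar construction $\mathrm{Bar}_jH=H^{\otimes j}$, whose outer faces use the counit.

For a reduced simplicial set $S$, let $\tau S$ be its fundamental monoid. It is generated by the edges, with the degenerate edge equal to $1$ and one relation $e_{02}=e_{01}e_{12}$ for each $2$-simplex. It is a group if $S$ is a Kan complex.

**Proposition 3.2.** *If $\tau S$ is a group, there is an equivalence of simplicial objects of $\mathrm{Coalg}$, natural in $S$,*
$$\Phi(\mathrm{Bar}_\bullet\Omega N(S))\simeq\mathbb Z[(\Omega|S|)^\bullet].$$
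*Here $(\Omega|S|)^\bullet$ is the Čech nerve of $*\to|S|$.*

*Proof.* By (2) and Proposition 2.1, we have $H_0\Omega N(S)=\mathbb Z[\tau S]$ as bialgebras for every reduced $S$.

First let $S$ be a wedge of copies of various $\bar\Delta^n$. Pair each face $F$ not containing $\min F+1$ with $F^+=F\cup\{\min F+1\}$. Only the edges $\{a,a+1\}$ remain unpaired. By (2), $Dg_{F^+}$ is $g_F$ plus a combination of generators of the form $g_{G^+}$ and of products of generators with smaller $\max-\min$.

Replacing $g_F$ by $Dg_{F^+}$ is therefore a triangular change of free generators. So $\Omega N(S)$ has homology only in degree $0$, and $\tau S$ is free on the unpaired edges. The map from $S$ to the nerve $B\tau S$ is a weak equivalence, since both are equivalent to the wedge of circles on those edges.

For general $S$, use the comonad $US=\coprod_n\coprod_{S_n}\Delta^n$. Let $S^k$ be $U^{k+1}S$ with its vertices identified, which is a wedge as above. For each $n$, the augmented simplicial set $(U^{\bullet+1}S)_n\to S_n$ has an extra degeneracy. Hence $\operatorname{hocolim}_k S^k\simeq S$. Moreover $\bar N_n(S^\bullet)\to\bar N_n(S)$ is a free simplicial resolution, because normalized chains are a natural retract of unnormalized chains.

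In each degree, $\mathrm{Bar}_j\Omega N(-)$ is naturally a direct sum of tensor products of the functors $\bar N_n$. Colimits of coalgebras are computed on underlying complexes. So the Eilenberg–Zilber and Künneth theorems give
$$\Phi(\mathrm{Bar}_j\Omega N(S))\simeq\operatorname{colim}_k\Phi(\mathrm{Bar}_j\Omega N(S^k)).$$

Free abelian groups in degree $0$ form a full symmetric monoidal subcategory of $\mathcal D$, and it is an ordinary category. Hence the identification on $H_0$ gives equivalences
$$\Phi(\mathrm{Bar}_j\Omega N(S^k))\simeq\mathbb Z[(\tau S^k)^j],$$
coherently natural in $j$, $k$ and $S$. The colimit is therefore $\mathbb Z[M^j]$, where $M$ is the simplicial monoid $\tau S^\bullet$.

Finally, $BM\simeq\operatorname{hocolim}_k B\tau S^k\simeq|S|$, and $\pi_0M=\tau S$. When this is a group, $M^\bullet$ is the Čech nerve of $*\to BM$. ∎

## 4. Proof of Theorem B

As in [M], we use an arithmetic square. As in [BB], we handle convergence by working with pro-objects, here in the form of functors. Two further points need an argument: the adelic corner in the absence of finite type, and a gluing map that is natural for all coalgebra maps.

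### 4.1. Points of a coalgebra

Enlarging the universe, let
$$\mathcal F=\mathrm{Ind}(\mathcal D^{op})=\mathrm{Fun}^{\rm ex}(\mathcal D,\mathrm{Sp}).$$
This is a $\mathbb Z$-linear presentably symmetric monoidal stable $\infty$-category [HA, §4.8.1]. Limits and colimits are computed pointwise. The Yoneda embedding $y:\mathcal D^{op}\to\mathcal F$ is exact and symmetric monoidal, and $\mathrm{map}(yM,\Theta)=\Theta(M)$.

For $\Lambda\in\mathrm{CAlg}(\mathcal F)$ and $C\in\mathrm{Coalg}$ put
$$G_\Lambda(C)=\mathrm{Map}_{\mathrm{CAlg}(\mathcal F)}(yC,\Lambda),\qquad G_\Lambda(X)=G_\Lambda(\mathbb Z[X]).$$
This construction preserves limits in $\Lambda$. Since $G_\Lambda(*)\simeq *$, the Yoneda lemma gives an essentially unique natural map $\eta:X\to G_\Lambda(X)$.

A connective $E_\infty$-$\mathbb Z$-algebra $A$ defines an algebra $M\mapsto M\otimes A$ in $\mathcal F$, which we also call $A$. We have
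$$G_A(C)\simeq\mathrm{Map}_{\mathrm{Coalg}(\mathrm{Mod}_A)}(A,C\otimes A). \tag{4}$$
Indeed, base change extends to a symmetric monoidal left adjoint between the Ind-categories, and its right adjoint sends the unit to this algebra.

For connective $V\in\mathcal D$, the natural map $\mathbb Z[\Omega^\infty V]\to V$ induces a map
$$\ell:G_\Lambda(\Omega^\infty V)\to\Omega^\infty\Lambda(V),$$
natural in $V$ and $\Lambda$.

Call $\Theta\in\mathcal F$ *tame* if $\Theta(\mathcal D_{\ge0})\subset \mathrm{Sp}_{\ge-c}$ for some $c$. Call it *rational* if its values are rational spectra.

**Lemma 4.1.** *Let $\Lambda$ be a tame commutative algebra.*

1. *If $X\to\{X_i\}$ is a map to a tower and the connectivity of $X\to X_i$ tends to infinity, then $G_\Lambda(X)\simeq\lim G_\Lambda(X_i)$.*
2. *$G_\Lambda$ preserves fibre sequences $F\to E\to B$ with $B$ simply connected.*
3. *If $\Lambda$ is rational, then $\ell$ is an equivalence for $V=\pi[n]$, for every abelian group $\pi$ and every $n\ge1$.*

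*Proof.* Call a map $f$ in $\mathcal F$ a *tame equivalence* if $\mathrm{map}(f,\Theta)$ is an equivalence for all tame $\Theta$. These maps are closed under colimits. They are closed under tensoring with $yM$, because $\Theta(M\otimes-)$ is tame. Hence they are closed under tensoring with any object, and are preserved by the free commutative algebra functor $\mathrm{Sym}$.

The monadic resolution now shows that an algebra map which is a tame equivalence induces an equivalence on $\mathrm{Map}_{\mathrm{CAlg}}(-,\Lambda)$. The same argument applies with "tame and rational" in place of "tame".

If $M\to\{M_i\}$ in $\mathcal D$ has connectivity tending to infinity, then $\Theta(M)\simeq\lim\Theta(M_i)$ for tame $\Theta$. That is, $\operatorname{colim}yM_i\to yM$ is a tame equivalence. This proves part 1.

For part 2, the pushout of algebras $y\mathbb Z[E]\otimes_{y\mathbb Z[B]}y\mathbb Z$ has underlying object
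$$\operatorname{colim}_s\,y\bigl(\mathrm{Tot}_s\,\mathbb Z[E\times B^\bullet]\bigr).$$
By the Eilenberg–Moore theorem [EM], the full totalization is $\mathbb Z[F]$. The $s$-th layer of the tower is $\Sigma^{-s}\mathbb Z[E]\otimes\tilde{\mathbb Z}[B]^{\otimes s}$, which is $s$-connective. So the map from the pushout to $y\mathbb Z[F]$ is a tame equivalence.

For part 3, a free resolution $0\to F_1\to F_0\to\pi\to0$ exhibits $K(\pi,n)$ as the fibre of $K(F_1,n+1)\to K(F_0,n+1)$. By part 2 we may therefore assume that $\pi$ is free.

Put $K=K(\pi,n)$. We test the algebra map $\mathrm{Sym}(yV)\to y\mathbb Z[K]$ against a tame rational $\Theta$. This gives
$$\Theta(\mathbb Z[K])\to\prod_k\Theta(V^{\otimes k})^{h\Sigma_k}. \tag{5}$$
Consider the composite
$$\Theta(V^{\otimes k})^{h\Sigma_k}\to\Theta(V^{\otimes k})\to\Theta(V^{\otimes k})_{h\Sigma_k}\to\Theta\bigl((V^{\otimes k})_{h\Sigma_k}\bigr).$$
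The first two maps compose to an equivalence by rationality. The last is an equivalence by tameness, using finite skeleta of $B\Sigma_k$. Tameness also lets $\Theta$ commute with the product over $k$, because $V^{\otimes k}$ is $k$-connective. Thus (5) is identified with $\Theta(f)$, where
$$f:\mathbb Z[K]\to\prod_k(V^{\otimes k})_{h\Sigma_k}\simeq\bigoplus_k(V^{\otimes k})_{h\Sigma_k}$$
is formed from the iterated diagonals and the fundamental class.

The map $f$ is natural in $\pi$. It is a rational equivalence: $H_*(K;\mathbb Q)$ is the free graded-commutative algebra on the primitives $V\otimes\mathbb Q$, and $f$ multiplies weight $k$ by $k!$.

Since $\Theta$ need not preserve direct sums, we need a bound on the torsion. Put $T_i(\pi)=H_i(\operatorname{cofib}f)$. This functor preserves filtered colimits and has finite values on free groups of finite rank. The $s$-th cross-effects of the source and target of $f$ are $s$-connective, so $\mathrm{cr}_sT_i=0$ for $s>i$. For any set $J$ we get
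$$T_i(\mathbb Z^{(J)})=\bigoplus_{J'\subset J,\ |J'|\le i}\mathrm{cr}_{|J'|}T_i(\mathbb Z,\dots,\mathbb Z),$$
and this group has finite exponent.

Being exact and rational, $\Theta$ therefore kills every Postnikov truncation of $\operatorname{cofib}f$. Being tame, it kills $\operatorname{cofib}f$. ∎

We also need a remark on components. A point of $G_\Lambda(X)$ induces a ring map $H^0(X;\mathbb Z)\to\pi_0\Lambda(\mathbb Z)$. Let $e_\alpha$ be the indicator function of a component $X_\alpha$. The algebra $y\mathbb Z[X_\alpha]$ is the direct factor of $y\mathbb Z[X]$ obtained by inverting $e_\alpha$. Hence:

$(*)$ *The map $G_\Lambda(X_\alpha)\to G_\Lambda(X)$ is the inclusion of the components on which $e_\alpha\mapsto1$.*

Suppose $A$ is an ordinary local ring. The images of the $e_\alpha$ are then the coordinates of an element of $H_0(X;A)$, and they are orthogonal idempotents with sum $1$. So $G_A(X)=\coprod_\alpha G_A(X_\alpha)$.

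### 4.2. The $p$-adic input

Put $\mathbb F=\bar{\mathbb F}_p$. We use two theorems, stated by means of (4). Neither requires finite type.

* **[BB, Theorem 1.2].** The functor $\mathbb F[-]$ from $p$-complete nilpotent spaces to $E_\infty$-$\mathbb F$-coalgebras is fully faithful. Hence $\eta:X\to G_{\mathbb F}(X)$ is $p$-completion for connected nilpotent $X$.
* **[Ri, Theorem C].** For connected $X$, the coalgebra $\mathbb F[X]$ is formally étale. In particular, the inclusion of $\mathbb F$ in the split square-zero extension $\mathbb F\oplus\mathbb F[1]$ induces an equivalence $G_{\mathbb F}(X)\simeq G_{\mathbb F\oplus\mathbb F[1]}(X)$.

For nilpotent spaces, $p$-completion is $H\mathbb F_p$-localization [BK].

The square-zero extension of Witt rings $W_{n+1}(\mathbb F)\to W_n(\mathbb F)$ is a pullback of $\mathbb F\to\mathbb F\oplus\mathbb F[1]$. By induction on $n$, if $X$ has nilpotent components then
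$$G_{W_n(\mathbb F)}(X)\simeq\coprod_\alpha (X_\alpha)^\wedge_p, \tag{6}$$
compatibly with $\eta$ and with the transition maps.

### 4.3. The gluing map

Define the following algebras, taking all limits in $\mathrm{CAlg}(\mathcal F)$:
$$\hat{\mathbf Z}=\prod_p\lim_n\mathbb Z/p^n,\qquad \mathbf W=\prod_p\lim_nW_n(\bar{\mathbb F}_p),$$
$$\mathbf A=\hat{\mathbf Z}\otimes\mathbb Q,\qquad \mathbf A[\xi]=\hat{\mathbf Z}\otimes\mathbb Q[\xi],\qquad \mathbf B=\mathbf W\otimes\mathbb Q.$$
For example, $\hat{\mathbf Z}(M)=\hat M=\prod_pM^\wedge_p$ and $\mathbf A(M)=\hat M\otimes\mathbb Q$. All five preserve connective objects, so they are tame.

Frobenius $\varphi$ defines an action of the group $\mathbb Z$ on $\mathbf W$ and $\mathbf B$. Let this group act trivially on $\hat{\mathbf Z}$ and $\mathbf A$, and on $\mathbf A[\xi]$ by $\varphi(\xi)=\xi+1$.

The map $\varphi-1$ is surjective on $W(\bar{\mathbb F}_p)$, so we can choose $\xi_p$ with $\varphi(\xi_p)=\xi_p+1$. The element $(\xi_p)_p$ of the discrete ring $\mathbf B(\mathbb Z)$ gives an equivariant map of $\hat{\mathbf Z}$-algebras $\mathbf A[\xi]\to\mathbf B$.

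On $W_n(\bar{\mathbb F}_p)$ and on $\mathbb Q[\xi]$, the map $\varphi-1$ is surjective, with kernels $\mathbb Z/p^n$ and $\mathbb Q$. Homotopy fixed points for $\varphi$ are a finite limit, so
$$\mathbf W^{h\varphi}\simeq\hat{\mathbf Z},\qquad \mathbf A[\xi]^{h\varphi}\simeq\mathbf A\simeq\mathbf B^{h\varphi}.$$
Thus, for every coalgebra $C$, the map $G_{\mathbf A[\xi]}(C)\to G_{\mathbf B}(C)$ is an equivalence on homotopy fixed points.

Let $\kappa$ be the coreflection of $\mathrm{Fun}(B\mathbb Z,\mathcal S)$ onto the full subcategory generated under colimits by the point. It fixes spaces with trivial action. It also inverts every map that is an equivalence on homotopy fixed points, because the point corepresents homotopy fixed points.

We obtain a natural map of underlying spaces
$$\gamma:\ \kappa G_{\mathbf W}\to\kappa G_{\mathbf B}\xleftarrow{\ \simeq\ }\kappa G_{\mathbf A[\xi]}\to G_{\mathbf A[\xi]}\xrightarrow{\ \xi\mapsto0\ }G_{\mathbf A}.$$
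Since the action on $G_{\hat{\mathbf Z}}$ is trivial, there is also a map $j:G_{\hat{\mathbf Z}}\to\kappa G_{\mathbf W}$. By construction, $\gamma j$ is the map induced by $\hat{\mathbf Z}\to\mathbf A$. Define
$$R(C)=G_{\mathbb Q}(C)\times_{G_{\mathbf A}(C)}\kappa G_{\mathbf W}(C).$$
Write $R(X)$ for $R(\mathbb Z[X])$. Since $R(*)\simeq *$, there is an essentially unique natural map $X\to R(X)$.

### 4.4. The map $X\to R(X)$ is an equivalence

Let $X$ have nilpotent components. By (6),
$$G_{\mathbf W}(X)\simeq\prod_p\coprod_\alpha(X_\alpha)^\wedge_p.$$
The action of $\varphi$ on this space is trivial. Indeed, each completion map is equivariant for the trivial action on $X_\alpha$, and localization is a functor. So $\kappa G_{\mathbf W}(X)\to G_{\mathbf W}(X)$ is an equivalence.

*Eilenberg–Mac Lane spaces.* Let $K=\Omega^\infty V$ with $V=\pi[n]$ and $n\ge1$. The $p$-th factor of $G_{\hat{\mathbf Z}}(K)=G_{\mathbf W}(K)^{h\varphi}$ is $H\mathbb F_p$-local. So $\eta$ extends, one prime at a time, to a map
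$$s:\prod_pK^\wedge_p\to G_{\hat{\mathbf Z}}(K).$$
Both $js$ and $\ell s$ are equivalences, because at each prime they are maps under $K$ between $p$-completions of $K$.

Lemma 4.1(3) and the formula for $\gamma j$ now identify the diagram defining $R(K)$ with
$$\Omega^\infty(V\otimes\mathbb Q)\to\Omega^\infty(\hat V\otimes\mathbb Q)\leftarrow\Omega^\infty\hat V.$$
The maps from $K$ to the two outer terms are the standard ones.

The middle term is rational, so maps into it from $K$ and from $K_{\mathbb Q}$ form equivalent spaces. Any difference between our commuting homotopy and the standard one can therefore be absorbed into a self-homotopy of the left-hand map. So our square is equivalent to $\Omega^\infty$ of the arithmetic square of $V$, which is cartesian.

*Connected nilpotent spaces.* The Postnikov tower of such a space refines to a tower of principal fibrations
$$X_{i+1}\to X_i\to K(\pi_i',n_i+1),$$
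with $X_0=*$, abelian groups $\pi'_i$, integers $n_i\ge1$, and connectivity of $X\to X_i$ tending to infinity. By Lemma 4.1(1) and (2), the functors $G_{\mathbb Q}$, $G_{\mathbf A}$ and $G_{\mathbf W}$ preserve these fibre sequences and the limit of the tower. Hence so does $R$, and $X\simeq R(X)$ by induction and passage to the limit.

*Several components.* Take a point of $R(X)$. Its rational coordinate lies in $G_{\mathbb Q}(X_\alpha)$ for a unique $\alpha$. Let $w$ be its coordinate in $G_{\mathbf W}(X)$. By the construction of $\gamma$, there is a point $v\in G_{\mathbf A[\xi]}(X)$ that has the same image as $w$ in $G_{\mathbf B}(X)$ and maps to $\gamma(w)$.

The element $v(e_\alpha)$ is an idempotent polynomial with constant term $1$, so it equals $1$. The ring $\prod_pW(\bar{\mathbb F}_p)$ embeds in its rationalization, so $w(e_\alpha)=1$ as well. By $(*)$, we conclude that $R(X)=\coprod_\alpha R(X_\alpha)\simeq X$. This proves Theorem B. ∎

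## 5. Proof of Theorem A

For a flat bounded connected $\chi$-coalgebra $C$, define
$$\rho(C)=\operatorname*{colim}_{[j]\in\Delta^{op}}R\,\Phi(\mathrm{Bar}_j\Omega C).$$
The term $j=0$ is contractible and supplies the base point. By flatness, an $\Omega$-quasi-isomorphism induces a quasi-isomorphism on each $\mathrm{Bar}_j\Omega C$. So $\rho$ inverts it.

Every component of $(\Omega X)^j$ is equivalent to a connected $H$-space, and hence is nilpotent. Proposition 3.2 and Theorem B give natural equivalences
$$\rho(C(X))\simeq\operatorname*{colim}_jR\bigl(\mathbb Z[(\Omega X)^j]\bigr)\simeq\operatorname*{colim}_j\,(\Omega X)^j\simeq X.$$
In the same way, $\rho(N(S))\simeq|S|$ for every reduced Kan complex $S$.

Weak equivalences of reduced Kan complexes induce $\Omega$-quasi-isomorphisms, by [RZ] or by Proposition 3.2. So $C$ descends to the localized categories, where $\rho$ is a left inverse to it. This gives statements 1 and 2. Statement 3 follows by applying $N$ to the zigzag. ∎

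## 6. The counterexamples

### Proof of Theorem C

Let $K$ be the standard simplicial $K(\mathbb Z,4)$. It has no nondegenerate simplices in dimensions $1,2,3$. Put $L=\bar N(K)\otimes\mathbb Q$, and let
$$L'=L\oplus(\mathbb Q/\mathbb Z)[3].$$
The differential of $L'$ is that of $L$, together with the map $L_4\to\mathbb Q\to\mathbb Q/\mathbb Z$ given by the fundamental cocycle. The projection $L'\to L$ is a chain map. So is the inclusion $\bar N(K)\to L'$, because the cocycle is integral.

Let $\bar A$ be the simplicial abelian group corresponding to $L'$ under the Dold–Kan equivalence. Each $\bar A_n$ is divisible, and its quotient by torsion is $\tilde{\mathbb Q}[K_n]$. The tensor product of a divisible group with a torsion group is zero, so
$$\bar A_n^{\otimes m}=\tilde{\mathbb Q}[K_n]^{\otimes m}\qquad(m\ge2).$$
The composite $\bar A_n\to\tilde{\mathbb Q}[K_n]\to\tilde{\mathbb Q}[K_n]^{\otimes2}$ is therefore a cocommutative, coassociative coproduct on $\bar A$. Adjoin a counit to get $A=\mathbb Z\oplus\bar A$. The inclusion above gives a map of simplicial coalgebras $\mathbb Z[K]\to A$.

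Likewise $L'^{\otimes m}=L^{\otimes m}$ for $m\geq2$. So there is an exact sequence of complexes
$$0\to\mathbb Z\oplus(\mathbb Q/\mathbb Z)[2]\to\Omega N(A)\to\bar\Omega L\to0,$$
where $\bar\Omega L$ is the augmentation ideal of the rational cobar construction of $K$. The homology of $\bar\Omega L$ is $\tilde H_*(K(\mathbb Z,3);\mathbb Q)$, a single copy of $\mathbb Q=H_4(K;\mathbb Q)$ in degree $3$. Up to sign, the connecting map is the projection $\mathbb Q\to\mathbb Q/\mathbb Z$.

Hence $\Omega N(A)$ has homology $\mathbb Z$ in degrees $0$ and $3$, and no other homology. The map $\Omega N(K)\to\Omega N(A)$ is an isomorphism on homology in these two degrees.

Now let $X$ be a connected space with $\Omega X\simeq S^3$. Choose a map $\mathrm{Sing}(X,x)\to K$ that is an isomorphism on $\pi_4$. On loop spaces it is an isomorphism on $H_0$ and $H_3$. By Proposition 3.2, the composite
$$\mathbb Z[\mathrm{Sing}(X,x)]\to\mathbb Z[K]\to A$$
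is an $\Omega$-quasi-isomorphism. Rector [Re] proved that there are uncountably many homotopy types of such $X$. They are all simply connected and of finite type. ∎

### Proof of Theorem D

*The spaces.* Let $B$ be the nerve of a nontrivial acyclic group $\Gamma$, such as Higman's group. Put $S^2=\Delta^2/\partial\Delta^2$. Using a simplicial model of $\mathbb{CP}^2$, set
$$K_1=S^2\wedge\mathbb{CP}^2,\qquad K_2=S^2\wedge(S^2\vee S^4),\qquad X_i=(B\times K_i)/(*\times K_i).$$
Then $\tau X_i=\Gamma$, so $N(X_i)\to C(|X_i|)$ is an $\Omega$-quasi-isomorphism by Proposition 3.2. The universal cover of $X_i$ is equivalent to the join $\Gamma*K_i$, which is a nonempty wedge of copies of $\Sigma K_i$. The operation $Sq^2$ distinguishes these covers, so $X_1\not\simeq X_2$.

*An $F_2\chi$-equivalence.* For a levelwise free simplicial abelian group $V$, make $\mathbb Z\oplus V$ a coalgebra with $V$ primitive. Let $A(V)$ be obtained from $\tilde{\mathbb Z}[B]\otimes(\mathbb Z\oplus V)$ by adjoining a counit.

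The functor $NA(-)$ sends weak equivalences to $\Omega$-quasi-isomorphisms. To see this, give cobar generators coming from the $q$-skeleton of $B$ filtration $q-1$. The quadratic differential lowers filtration. The associated graded complex is then a tensor algebra with linear differential, and the Künneth theorem applies. The filtration is exhaustive and bounded below, so the claim follows.

Let $V_i\subset\mathbb Z[K_i]$ be spanned by the elements $e-*$. Then $\mathbb Z[X_i]=A(V_i)$ as simplicial groups. Their iterated coproducts differ by terms in which at least two factors involve $e-*$.

These terms contribute nothing to the action of $F_2\chi$. A simplex $e\neq *$ determines a surjection $[n]\to[2]$, and every face of $e$ other than $*$ meets all three fibres. If two faces $F_a,F_b$ of an interval cut do so, the word contains a subsequence $abab$ or $baba$. But $F_2\chi$ is spanned by the words with no such subsequence. So $N(X_i)=NA(V_i)$ as $F_2\chi$-coalgebras.

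The free complexes $NV_1$ and $NV_2$ have isomorphic homology, so they are homotopy equivalent. A mapping cylinder gives an injection $V_1\oplus V_2\to V$ with levelwise free cokernel, such that each $V_i\to V$ is a weak equivalence. Put $C'=NA(V)$. We obtain $\Omega$-quasi-isomorphisms of $F_2\chi$-coalgebras
$$N(X_1)\to C'\leftarrow N(X_2).$$

*Extending the structure.* Construct $F_2\chi\to\mathcal Q\xrightarrow{\sim}\chi$ by freely attaching operations of arity at least $2$. Then $\mathcal Q$ is a $\Sigma$-free $E_\infty$-operad, and $F_2\chi\to\mathcal Q$ has the left lifting property against surjective quasi-isomorphisms of operads.

The subcomplex $C''=N(X_1\cup_BX_2)\subset C'$ is a $\chi$-coalgebra. The quotient $C'/C''$ is degreewise free, and it is acyclic because $B$ is acyclic. So it is contractible.

Let $\mathcal P$ be the operad of cooperations on $C'$ that preserve $C''$. Restriction from $\mathcal P$ to the coendomorphism operad of $C''$ is surjective. Its kernel in arity $r$ is the acyclic complex $\mathrm{Hom}(C'/C'',C'^{\otimes r})$.

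The lifting property gives a $\mathcal Q$-structure on $C'$ that extends both its $F_2\chi$-structure and the $\mathcal Q$-structure of $C''$. The two displayed maps are then $\Omega$-quasi-isomorphisms of flat connected $\mathcal Q$-coalgebras. ∎

## References

* [Ba] H.-J. Baues, *The cobar construction as a Hopf algebra*, Invent. Math. 132 (1998).
* [BB] T. Bachmann, R. Burklund, *$\mathbb E_\infty$-coalgebras and $p$-adic homotopy theory*, arXiv:2402.15850.
* [BF] C. Berger, B. Fresse, *Combinatorial operad actions on cochains*, Math. Proc. Cambridge Philos. Soc. 137 (2004).
* [BH] J. Blomquist, J. Harper, *Integral chains and Bousfield–Kan completion*, arXiv:1611.04157.
* [BK] A. K. Bousfield, D. Kan, *Homotopy limits, completions and localizations*, Lecture Notes in Math. 304 (1972).
* [EM] S. Eilenberg, J. C. Moore, *Homology and fibrations I*, Comment. Math. Helv. 40 (1966).
* [F] B. Fresse, *The bar construction of an algebra as an E-infinite Hopf algebra*, arXiv:math/0303027.
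* [HA] J. Lurie, *Higher Algebra* (2017).
* [M] M. Mandell, *Cochains and homotopy type*, Publ. Math. IHÉS 103 (2006).
* [MR] A. Medina-Mardones, M. Rivera, *Adams' cobar construction as a monoidal $E_\infty$-coalgebra model of the based loop space*, arXiv:2108.02790.
* [Re] D. Rector, *Loop structures on the homotopy type of $S^3$*, in Lecture Notes in Math. 249 (1971).
* [Ri] F. Riedel, *On the deformation theory of $\mathbb E_\infty$-coalgebras*, arXiv:2303.12958.
* [RR] G. Raptis, M. Rivera, *The simplicial coalgebra of chains under three different notions of weak equivalence*, arXiv:2206.06335.
* [RWZ1] M. Rivera, F. Wierstra, M. Zeinalian, *The functor of singular chains detects weak homotopy equivalences*, Proc. Amer. Math. Soc. 147 (2019).
* [RWZ2] M. Rivera, F. Wierstra, M. Zeinalian, *The simplicial coalgebra of chains determines homotopy types rationally and one prime at a time*, Trans. Amer. Math. Soc. 375 (2022).
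* [RZ] M. Rivera, M. Zeinalian, *Singular chains and the fundamental group*, arXiv:1807.06410.
* [Sm] J. R. Smith, *m-structures determine integral homotopy type*, arXiv:math/9809151.
* [St] M. Stelzer, *Pointed integral coalgebras and $R$-local homotopy theory*, arXiv:2604.00713.
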